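\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\db}{\overline\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\parskip=6pt
\title{\bf Extension, a technique to compactify}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the $L^2$ extension theorem detects algebraic varieties: a Stein Riemann domain over $\bC^n$ is algebraic precisely when it carries only finitely many independent holomorphic functions integrable against the Fubini--Study volume. We apply this to the problem of compactifying complete K\"ahler manifolds of finite volume. If the metric is Hodge, the Ricci curvature is bounded below, and the Betti numbers are finite, the manifold is quasiprojective; no bound on sectional curvature is needed. We also show that the volumes of complete K\"ahler--Einstein $n$--folds with $\Ric=-\omega$ form a well ordered set.
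\end{abstract}

\section{Introduction}

The starting point of this paper is the sharp Ohsawa--Takegoshi theorem that Lempert obtains in \cite{L} by extrapolation, following \cite{OT,BL}. Extension theorems are a principal source of integrable holomorphic functions. Here we ask what a Stein manifold must look like if, in spite of them, it carries only finitely many independent ones. We then use the answer to compactify K\"ahler manifolds.

For square integrable functions the question is old. The Bergman space of a plane domain is zero or infinite dimensional, \cite{W}, and B\l ocki and Zwonek approached the same alternative for pseudoconvex domains in $\bC^n$ by a monotonicity argument akin to extrapolation, \cite{BZ}. Yuan has recently shown that the alternative fails, \cite{Yu}. It turns out that there is a complete answer if the exponent $2$ is replaced by $1$, so that simple poles become integrable, and the Fubini--Study volume is used.

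Let $F:X\to\bC^n$ be a Riemann domain, that is, a locally biholomorphic map of a connected complex manifold. With $\lambda$ denoting Lebesgue measure, put
$$
\mu=(1+|F|^2)^{-n-1}F^*\lambda,\qquad A^p(X,F)=\cO(X)\cap L^p(\mu).
$$
We call $(X,F)$ algebraic if $X$ has the structure of a smooth algebraic variety on which $F$ is regular.

\begin{thm}
A Stein Riemann domain $(X,F)$ is algebraic if and only if $A^1(X,F)$ is finite dimensional.
\end{thm}

Section 3 contains an intrinsic version, in terms of pluricanonical forms. The main application is to a problem raised by Yau, \cite{Ya}: when is a complete K\"ahler manifold of finite volume a Zariski open subset of a projective variety? By an {\it algebraic exhaustion} of a connected complex manifold $M$ we mean open sets $U_1\subset U_2\subset\dots$ with union $M$, such that $M\setminus U_j$ is analytic, $U_j$ is a smooth quasiprojective variety, and $U_j$ is a Zariski open subvariety of $U_{j+1}$.

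\begin{thm}
Let $(M,\omega)$ be a connected complete K\"ahler manifold of finite volume, with Ricci curvature bounded below. Suppose the curvature form $\theta$ of some hermitian holomorphic line bundle $L\to M$ satisfies $C^{-1}\omega\le\theta\le C\omega$. Then $M$ has an algebraic exhaustion. If its even Betti numbers are finite, $M$ is biholomorphic to a quasiprojective variety.
\end{thm}

Conversely, a quasiprojective manifold has finite Betti numbers, and its standard metrics of Poincar\'e type satisfy the assumptions. So Theorem 1.2 characterizes quasiprojective manifolds, as Kodaira's embedding theorem characterizes projective ones. The Ricci bound cannot be omitted: $\bC\setminus\mathbb Z$ has complete metrics of finite area, and on an open Riemann surface every area form is a curvature form.

For negative Ricci curvature more is true. Recall that the volume of a divisor $D$ on a projective $n$--fold is $\vol D=\limsup_m n!\,m^{-n}h^0(mD)$.

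\begin{thm}
Let $(M,\omega)$ be a connected complete K\"ahler $n$--fold of finite volume, with $-C\omega\le\Ric\le-C^{-1}\omega$.

(i) There are an analytic set $Z\subset M$ of codimension at least two, a projective manifold $Y$, and a simple normal crossing divisor $B\subset Y$, such that $M\setminus Z$ is biholomorphic to $Y\setminus B$ and
\begin{equation}
\int_M\Big(-\frac{\Ric}{2\pi}\Big)^n=\vol(K_Y+B).
\end{equation}

(ii) $M$ is quasiprojective if its even Betti numbers are finite, or if $n\le4$, or more generally if the ring $\bigoplus_mH^0(Y,m(K_Y+B))$ is finitely generated.
\end{thm}

\begin{cor}
For each $n$, the finite volumes of connected complete K\"ahler $n$--folds with $\Ric=-\omega$ form a well ordered set. In particular, they are bounded below by a positive number that depends only on $n$.
\end{cor}

These results apply, for instance, to any manifold covered by a bounded pseudoconvex domain, if its complete K\"ahler--Einstein metric, \cite{MY}, has finite volume. When $n\ge5$ we do not prove that the ring in (ii) is always finitely generated. This is predicted by the minimal model and abundance conjectures. A proof of log abundance has been announced, \cite{OA}, see also \cite{CP}, but nothing below depends on it.

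The compactification problem has a long history. Siu and Yau solved it for pinched negative sectional curvature, \cite{SY}, and Nadel and Tsuji under a pseudoconcavity assumption, \cite{NT}. Mok \cite{M2} for surfaces, and Mok and Zhong \cite{MZ} in general, treated manifolds of finite topological type with bounded curvature tensor; see also Yeung \cite{Ye}. To my knowledge, the case when only the Ricci curvature is controlled was open, even for K\"ahler--Einstein metrics.

Our overall plan is that of \cite{M1,D,MZ}: bound orders of vanishing as Siegel did, construct Zariski open pieces, and assemble them with the help of Betti numbers. Two ingredients make bounds on the curvature tensor unnecessary. One is Theorem 1.1, which takes the place of the B\'ezout estimates of \cite{MZ}. The other is a weighted estimate in the manner of Agmon \cite{A}, which uses only the gradient of the weight. It yields sections that decay faster than the volume of unit balls can. Under bounded geometry exponential decay of this kind is familiar, \cite{MM}. The device of extending a function with a pole from a line appears in \cite{NZZ}, and the dimension of unweighted $L^p$ Bergman spaces is studied in \cite{BN}.

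\section{Background}

We need the following special case of \cite[Theorem 4.2]{L}. {\it Let $v$ be a holomorphic submersion of a Stein manifold $W$ into the unit ball of $\bC^c$, and let $f$ be a holomorphic form of top degree on $v^{-1}(0)$. Then there is a holomorphic form $G$ of top degree on $W$, equal to $f\wedge dv_1\wedge\dots\wedge dv_c$ along $v^{-1}(0)$, such that $|\int G\wedge\overline G|\le C|\int f\wedge\overline f|$. Here $C$ depends only on the dimensions.} (In the notation of \cite{L}, take $r=|v|^2$.)

The next lemma is a consequence. For $p=2$ it goes back to Ohsawa \cite{O}, and the passage to $p=1$ is due to Berndtsson and P\u aun \cite{BP}.

\begin{lem}
Let $(X,F)$ be a Stein Riemann domain, $\Lambda\subset\bC^n$ an affine subspace of codimension $c$ with Lebesgue measure $\lambda_\Lambda$, and $p=1$ or $2$. If $h\in\cO(F^{-1}\Lambda)$ satisfies
$$
I=\int_{F^{-1}\Lambda}|h|^p(1+|F|^2)^{c-n}F^*\lambda_\Lambda<\infty,
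$$
then $h$ extends to a function in $A^p(X,F)$.
\end{lem}

When $\Lambda$ is a point, $\lambda_\Lambda$ is the counting measure.

\begin{proof}
The case $c=0$ is trivial. Otherwise, after a rigid motion, which changes the weights by bounded factors, we can write $F=(z,w)$ with $F^{-1}\Lambda=\{w=0\}$. Put $\alpha=(1+|F|^2)^{c-n}$ and $\beta=(1+|w|^2)^{-c-1}$. Since $\alpha\beta\ge(1+|F|^2)^{-n-1}$, it suffices to find an extension $g$ with $\int|g|^p\alpha\beta<\infty$. Integrals in this proof are against the pull backs of Lebesgue measures.

Let $X'\subset X$ be a Stein open set and $\varphi$ a smooth plurisubharmonic function on $X'$. We claim that $h$ has an extension $g\in\cO(X')$ with
\begin{equation}
\int_{X'}|g|^2e^{-\varphi}\beta\le C\int_{X'\cap\{w=0\}}|h|^2e^{-\varphi},
\end{equation}
$C$ depending only on the dimensions. Indeed,
$$
W=\{(x,t,\zeta)\in X'\times\bC^*\times\bC:\ |t|^2(1+|w(x)|^2)<1,\ |\zeta|^2<e^{-\varphi(x)}\}
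$$
is Stein, and $v=tw$ is a submersion of $W$ into the unit ball. Apply the theorem above to $f=h\,dz\wedge dt\wedge d\zeta$. We obtain an extension of $t^ch$ to $W$, whose squared $L^2$ norm is at most a constant times the right side of (2.1). Let $g$ be the coefficient of $t^c\zeta^0$ in its Laurent expansion. Then $g$ extends $h$, and (2.1) follows from the orthogonality of monomials.

If $p=2$, take $X'=X$ and $\varphi=-\log\alpha$. If $p=1$, take $X'$ relatively compact. Let $\gamma$ be the infimum of $\int_{X'}|g|\alpha\beta$ over holomorphic extensions $g$ of $h$ to $X'$; it is finite by Cartan's Theorem B. Given one such $g$ and $\varepsilon>0$, use (2.1) with $\varphi=-\log\alpha+\frac12\log(|g|^2+\varepsilon)$. The right side is at most $CI$. For the new extension $g'$ the Cauchy--Schwarz inequality gives
$$
\gamma^2\le\Big(\int_{X'}|g'|\alpha\beta\Big)^2\le CI\int_{X'}(|g|^2+\varepsilon)^{1/2}\alpha\beta .
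$$
Hence $\gamma^2\le CI\gamma$, and $\gamma\le CI$. Exhausting $X$ by such $X'$, Montel's theorem and Fatou's lemma complete the proof.
\end{proof}

We will also use a classical fact about Riemann surfaces.

\begin{lem}
If the integrable holomorphic quadratic differentials on a connected Riemann surface $T$ form a finite dimensional space, then $T$ is a compact surface with finitely many points removed.
\end{lem}

\begin{proof}
If $T$ has $g$ handles, it has $2g$ closed $1$--forms of compact support with nonsingular intersection matrix. Their $L^2$ harmonic parts are independent, so there are at least $g$ independent $L^2$ holomorphic $1$--forms. Multiplying by one of them, we get $g$ integrable quadratic differentials. Thus $T$ has finite genus, and so embeds in a compact surface $\overline T$. By Riemann--Roch, $k$ points of $\overline T\setminus T$ give at least $k-3$ independent quadratic differentials with at worst simple poles at these points. They are integrable, so $k$ is bounded.
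\end{proof}

A function holomorphic off an analytic hypersurface and locally integrable across it has at worst simple poles there. If it is locally square integrable, it has no poles. Both facts follow from Laurent expansion at regular points of the hypersurface.

An $m$--canonical form $s$ on a complex manifold $M$ defines a measure $|s|^{2/m}$. Let $R_m(M)$ be the space of holomorphic $s$ for which this measure is finite. By H\"older's inequality $R(M)=\bigoplus_m R_m(M)$ is a graded algebra. If $U=Y\setminus B$, with $Y$ a projective manifold and $B$ a simple normal crossing divisor, then by Sakai \cite{S}
\begin{equation}
R_m(U)=H^0(Y,mK_Y+(m-1)B).
\end{equation}

Finally, a rational function on a smooth variety is regular wherever it is holomorphic, and we have the following.

\begin{lem}
Let $W$ be a smooth irreducible variety, and $g$ a meromorphic function on the complement of a proper analytic subset of $W$. If $g$ is algebraic over $\bC(W)$, it is rational.
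\end{lem}

\begin{proof}
The minimal polynomial of $g$ defines a connected unramified covering of a Zariski open subset of $W$. It stays connected when a proper analytic subset is removed from the base. Since $g$ then provides a section, the covering has one sheet.
\end{proof}

\section{The main results}

\begin{proof}[Proof of Theorem 1.1]
Suppose $N=\dim A^1(X,F)<\infty$, and let $g_1,\dots,g_N$ be a basis. By Lemma 2.1 with $c=n$, every finitely supported function on a fiber of $F$ extends to a function in $A^1(X,F)$. Hence the fibers have at most $N$ points, and the $g_i$ separate the points of each fiber.

{\it Curves.} Let $\ell\subset\bC^n$ be a line with affine coordinate $\zeta$, and $T$ a component of $F^{-1}\ell$. If $h\,d\zeta^2$ is an integrable holomorphic quadratic differential on $T$, we set $h=0$ on the other components. By Lemma 2.1, $h$ extends to a function in $A^1(X,F)$. So Lemma 2.2 applies, and $T$ is a compact surface $\overline T$ with finitely many punctures. As $\zeta$ takes no value more than $N$ times, it is meromorphic on $\overline T$ by Picard's theorem.

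{\it Functions.} We show that each $g\in A^1(X,F)$ is algebraic over $\bC(F)$. By Fubini's theorem, for almost every $\ell$ parallel to a given coordinate axis
$$
\int_T|g|(1+|\zeta|^2)^{-n-1}F^*\lambda_\ell<\infty .
$$
Near a puncture, with local coordinate $\tau$, the measure here dominates a power of $|\tau|$ times the area. Therefore $g$ is meromorphic on $\overline T$, and so it is an algebraic function of $\zeta$.

Now work in a small polydisc in $X$, with coordinates $F$. For some $e$ the Wronskian with respect to $\zeta$ of the functions $\zeta^ig^j$, $0\le i,j\le e$, vanishes on a set of positive measure. It then vanishes identically. Thus $g$ is algebraic in each variable separately. By \cite[Chapter IX]{BM} such a function is algebraic, and the resulting relation holds on all of $X$.

{\it The variety.} Let $V$ be the normalization of $\bC^n$ in the finite extension $\bC(F,g_1,\dots,g_N)$ of $\bC(F)$, and $\overline F:V\to\bC^n$ the finite projection. Regular functions on $V$ are integral over $\bC[F]$, so they are holomorphic on $X$. They define a holomorphic map $\iota:X\to V$ with $\overline F\circ\iota=F$. Locally $\iota\circ F^{-1}$ is a section of $\overline F$ over a ball. Its image is an irreducible component of the preimage of the ball, hence a connected component, since $V$ is normal. So $\iota$ and $\overline F$ are locally biholomorphic at $x$ and $\iota(x)$, for each $x\in X$.

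Let $V^0\subset V$ be the Zariski open set where $\overline F$ is \'etale and all $g_i$ are regular. It is connected, and we have just seen that $\iota(X)\subset V^0$. Further, $\iota$ is injective, because the $g_i$ separate points in fibers. We identify $X$ with an open subset of $V^0$.

{\it The boundary.} Suppose $X\ne V^0$. Join a boundary point of $X$ in $V^0$ to a nearby point $x\in X$ by a small disc lying over a line $\ell$. Let $T$ be the component of $F^{-1}\ell$ through $x$. The disc meets $T$ but is not contained in it, and $T$ is closed in $X$. So some sequence $y_j\in T$ converges to a point $y\in V^0\setminus X$. Passing to a subsequence, in $\overline T$ it converges to a puncture $b$ with $\zeta(b)\ne\infty$.

Let $b'\in\overline T$ be a pole of $\zeta$, and $\eta$ a meromorphic $1$--form on $\overline T$ whose only poles are simple ones at $b$ and $b'$. Then $h=\eta/d\zeta$ is holomorphic on $T$ and has a pole at $b$. Moreover,
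$$
\int_T|h|(1+|\zeta|^2)^{-1}F^*\lambda_\ell=\text{const}\int_{\overline T}|\eta|\,\frac{|d\zeta|}{1+|\zeta|^2}<\infty,
$$
since the spherical derivative of $\zeta$ is bounded on $\overline T$. By Lemma 2.1, $h$ extends to some $g\in A^1(X,F)$. Then $g$ is regular at $y$, and yet $g(y_j)\to\infty$. This contradiction shows that $X=V^0$ is algebraic.

Conversely, let $(X,F)$ be algebraic. By Zariski's main theorem $X$ is quasiaffine. So it is the complement of a divisor $D$ in a projective manifold $\overline X$ to which $F$ extends as a morphism into $\bP^n$. On $\overline X$ we have $\mu=|J|^2dV$, where $dV$ is a smooth volume form and the Jacobian $J$ is a section of a hermitian line bundle $E$. Multiplication by $J^2$ embeds $A^1(X,F)$ in $H^0(\overline X,E^2\otimes\cO(D))$, which is finite dimensional.
\end{proof}

Riemann domains arise from line bundles as follows. Let $L$ be a holomorphic line bundle over a connected $n$--fold $M$, and $s=(s_0,\dots,s_n)$ holomorphic sections of $L^m$, with $s_0\not\equiv0$. Put
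$$
F_s=\Big(\frac{s_1}{s_0},\dots,\frac{s_n}{s_0}\Big),\qquad
J_s=s_0^{n+1}\,d\frac{s_1}{s_0}\wedge\dots\wedge d\frac{s_n}{s_0},\qquad
X_s=\{s_0J_s\ne0\}.
$$
Here $J_s$ is a holomorphic section of $K_M\otimes L^{m(n+1)}$ over all of $M$. Indeed, with any connection $\nabla$ compatible with the holomorphic structure,
\begin{equation}
J_s=\sum_j(-1)^js_j\bigwedge_{i\ne j}\nabla s_i .
\end{equation}
If $X_s$ is not empty, $(X_s,F_s)$ is a Riemann domain, and up to a constant factor its measure is
\begin{equation}
\mu=|J_s|^2\,\Sigma^{-n-1},\qquad\text{where }\Sigma=\sum_i|s_i|^2 .
\end{equation}

\begin{thm}
Let $\cR=\bigoplus\cR_m$ be a graded subalgebra of $\bigoplus H^0(M,L^m)$. Suppose that

(a) $M$ is covered by sets $X_s$ for which $s\in\cR_m^{n+1}$ with some $m$, and $(X_s,F_s)$ is algebraic;

(b) any $n+1$ quotients of elements of $\cR$ of equal degrees are algebraically dependent.

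\noindent Then $M$ has an algebraic exhaustion by sets $U_j$, and finitely many of the sections in (a) generate elements of one degree that define an unramified morphism $U_j\to\bP^{N_j}$. If the even Betti numbers of $M$ are finite, then $M=U_j$ for large $j$.
\end{thm}

\begin{proof}
Take two nonempty sets $X_s,X_t$ as in (a). By (b) the components of $F_t$ are algebraic over $\bC(F_s)$, and hence so are all rational functions of $X_t$. By Lemma 2.3 these are rational on $X_s$, and vice versa. So the identity map of $X_s\cap X_t$ is a birational map $X_s\dashrightarrow X_t$. It is regular at the points of $X_s\cap X_t$, being holomorphic there. If it is regular at $x\in X_s$, then by continuity its value is $x$, so $x\in X_t$. Thus $X_s\cap X_t$ is Zariski open in both sets, and inherits the same structure from both.

It follows that a finite union $U$ of sets $X_s$ is a smooth variety, separated because it is Hausdorff. Let $k$ be a common multiple of the degrees $m$ involved. The sections $s_is_0^{k/m-1}$, for all $i$ and all $s$ involved, define a holomorphic immersion $U\to\bP^N$. It is a morphism by (b) and Lemma 2.3. By Zariski's main theorem $U$ is quasiprojective. A countable subcover of the cover in (a) now gives the exhaustion.

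Suppose none of the sets $Z_j=M\setminus U_j$ is empty. Their dimensions are eventually equal to some $e<n$. For large $j$, then, $Z_j$ has infinitely many irreducible components of dimension $e$. For otherwise a later $U_i$ would meet all of them, and $\dim Z_i<e$. With $c=n-e$ and rational coefficients, consider the exact sequence
$$
H^{2c-1}(U_j)\to H^{2c}(M,U_j)\to H^{2c}(M).
$$
The first space is finite dimensional. The second is the Borel--Moore homology of $Z_j$ in top degree $2e$, which is a product of one copy of $\bQ$ for each $e$--dimensional component. Hence $H^{2c}(M)$ is infinite dimensional.
\end{proof}

Here is the intrinsic form of Theorem 1.1.

\begin{thm}
Let $M$ be a connected Stein manifold with all $R_m(M)$ finite dimensional. If $s\in R_k(M)^{n+1}$ and $X_s\ne\emptyset$, then $(X_s,F_s)$ is algebraic. If such sets $X_s$ cover $M$, then $M$ has an algebraic exhaustion, and it is quasiprojective when its even Betti numbers are finite.
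\end{thm}

\begin{proof}
We drop the subscript $s$. The set $X$ is Stein, and $J$ is an $l$--canonical form with $l=1+(n+1)k$. If $g\in A^2(X,F)$, then by (3.2) $gJ$ is locally square integrable on $M$, hence holomorphic there. Also
$$
|gJ|^{2/l}=(|g|^2\mu)^{1/l}\,(\Sigma^{1/k})^{1-1/l},
$$
so $gJ\in R_l(M)$ by H\"older's inequality. Thus $A^2(X,F)$ is finite dimensional. By Lemma 2.1 the cardinality of the fibers of $F$ is bounded. So $\mu$ is finite, we can take $g=1$, and $J\in R_l(M)$.

If now $g\in A^1(X,F)$, the same computation shows that $gJ^2\in R_{2l}(X)$. This form is locally integrable on $M$, so it has at worst simple poles along $M\setminus X$. Hence $g\mapsto gJ^3s_0$ embeds $A^1(X,F)$ in $R_{3l+k}(M)$, and Theorem 1.1 applies.

By (2.2) all elements of $R(M)$ are regular forms on the variety $X$. This gives (b) of Theorem 3.1 with $\cR=R(M)$, and the rest follows.
\end{proof}

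Some supply of forms must be assumed here, as the product of $\bC$ and a disc shows.

\section{Application. Compactifying K\"ahler manifolds}

In this section $(M,\omega)$ is a connected complete K\"ahler $n$--fold of finite volume. Integrals, and the $L^2$ norm $\|\ \|$, refer to the Riemannian volume. We write $r$ for the distance from a fixed point $o$, and use the cut offs $\chi_R=\min(1,(R-r)^+)$. The gradient of $\chi_R$ has norm at most $1$, and is supported where $R-1\le r\le R$.

If $E\to M$ is a hermitian holomorphic line bundle with curvature $\Theta$, we normalize the trace so that $\Delta\log|e|^2=-\tr\Theta$ for local holomorphic frames $e$. Let $\cN(E)$ be the space of holomorphic sections $\sigma$ with $\log^+|\sigma|\in L^2$. It contains every holomorphic section that is in $L^p$ for some $p>0$. Products of sections of class $\cN$ are of class $\cN$.

\begin{lem}
If $f=(\tr\Theta)^+$ is integrable, then $\dim\cN(E)\le C(1+\int f)^n$, where $C$ depends only on $(M,\omega)$.
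\end{lem}

\begin{proof}
Let $0\ne\sigma\in\cN(E)$, $\varepsilon>0$, and $v=1+\log(1+|\sigma|^2/\varepsilon)$. Then $v\ge1$, $v\in L^2$, and $\Delta v\ge-f$. Multiply the last inequality by $\chi_R^2(1-1/v)$ and integrate by parts:
$$
\int\chi_R^2\frac{|\nabla v|^2}{v^2}\le\int f+2\int\chi_R|\nabla\chi_R||\nabla v|
\le\int f+\frac12\int\chi_R^2\frac{|\nabla v|^2}{v^2}+2\int v^2 .
$$
So $\nabla v/v\in L^2$, whence $\nabla v\in L^1$. Therefore $\int\chi_R\Delta v\to0$ as $R\to\infty$, and the nonnegative function $\Delta v+f$ has integral $\int f$.

Letting $\varepsilon\to0$, we find that the positive measure $\Delta\log|\sigma|^2+f$ has mass at most $\int f$. By the Poincar\'e--Lelong formula, the area of the divisor of $\sigma$ is then at most a constant times $\int f$. By Lelong's inequality in a fixed coordinate ball, so is the order of vanishing of $\sigma$ at $o$. Counting jets at $o$ gives the lemma.
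\end{proof}

This already has a consequence that involves no curvature bounds at all. It is reminiscent of Huber's theorem on surfaces of finite total curvature.

\begin{cor}
If moreover $M$ is Stein, $\Ric<0$, and the scalar curvature is integrable, then $M$ has an algebraic exhaustion. It is quasiprojective if its even Betti numbers are finite.
\end{cor}

\begin{proof}
The spaces $R_m(M)\subset\cN(K_M^m)$ are finite dimensional by Lemma 4.1. Since $K_M$ is positive, H\"ormander's theorem gives, for any $x\in M$ and large $m$, holomorphic $L^2$ sections of $K_M^m$ with arbitrary $1$--jets at $x$. They belong to $R_m(M)$ as the volume is finite. Now apply Theorem 3.2.
\end{proof}

From here on we make the assumptions of Theorem 1.2. A holomorphic section $s$ of $L^m$ satisfies
\begin{equation}
\Delta|s|^2\ge|\nabla s|^2-b^2|s|^2,
\end{equation}
with a constant $b$ that depends on $m$.

\begin{lem}
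There is an $a_0>0$, independent of $m$, such that for $0<p\le2$ and all holomorphic sections $s$ of $L^m$
$$
|s(x)|^p\le C_{m,p}\,e^{a_0r(x)}\int_{B(x,1)}|s|^p,\qquad x\in M .
$$
In particular, $s$ tends to $0$ at infinity if $e^{a_0r}s\in L^2$.
\end{lem}

\begin{proof}
By (4.1) the function $e^{bt}|s|^2$ is subharmonic on $M\times\bR$, whose Ricci curvature is bounded below. The mean value inequality of Li and Schoen, \cite[Theorem 2.1]{LS}, bounds the $q$'th power of a nonnegative subharmonic function at a point by a constant times its average over the unit ball. The constant depends only on $q$, the dimension, and the Ricci bound. With $q=p/2$ this gives
$$
|s(x)|^p\le\frac{C_{m,p}}{\vol B(x,1/2)}\int_{B(x,1)}|s|^p .
$$
By the Bishop--Gromov inequality, with $a_0$ depending only on $n$ and the Ricci bound,
$$
\vol B(x,1/2)\ge C^{-1}e^{-a_0r(x)}\vol B(x,r(x)+1)\ge C^{-1}e^{-a_0r(x)}\vol B(o,1).\qedhere
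$$
\end{proof}

The point of the next lemma is that it assumes nothing about the second derivatives of the weight.

\begin{lem}
For each $a>0$ there is an $m(a)$ with the following property. Let $m\ge m(a)$, let $\rho:M\to\bR$ be $a$--Lipschitz and bounded below, and let $\sigma$ be a compactly supported Lipschitz section of $L^m$. Then there is a holomorphic section $s$ of $L^m$ such that
$$
\|e^\rho(s-\sigma)\|\le\|e^\rho\,\db\sigma\|.
$$
\end{lem}

\begin{proof}
The curvature of $L^m\otimes K_M^{-1}$ is $m\theta+\Ric$. So the Bochner--Kodaira inequality, for compactly supported Lipschitz $(0,1)$--forms $\gamma$ with values in $L^m$, reads
$$
\kappa_m\|\gamma\|^2\le\|\db\gamma\|^2+\|\db^*\gamma\|^2,\qquad\text{with }\kappa_m\to\infty .
$$
Put $\gamma=e^{-\rho}\beta$, where $\beta$ is a test form. The terms in which $\rho$ is differentiated contribute at most $Ca^2\|\gamma\|^2$, with $C$ independent of $m$. For large $m$ they can be absorbed, and
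$$
\|e^{-\rho}\beta\|^2\le\|e^{-\rho}\db^*\beta\|^2+\|e^{-\rho}\db\beta\|^2 .
$$
By the Hahn--Banach theorem there are a section $u$ and a $(0,2)$--form $w$ with $\|e^\rho u\|^2+\|e^\rho w\|^2\le\|e^\rho\db\sigma\|^2$, such that for all test forms $\beta$
$$
\langle\beta,\db\sigma\rangle=\langle\db^*\beta,u\rangle+\langle\db\beta,w\rangle .
$$
Taking $\beta=\db\psi$ with $\psi$ a test section, we see that $s=\sigma-u$ solves $\db^*\db s=0$, and so it is smooth. It is in $L^2$ because $\rho$ is bounded below. Pairing the equation with $\chi_R^2s$ gives $\|\chi_R\db s\|\le2\|\,|\db\chi_R|\,s\|\to0$. Thus $s$ is holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
We apply Theorem 3.1 with $\cR_m=\cN(L^m)$. By Lemma 4.1, $\dim\cR_m=O(m^n)$. In $n+2$ given elements of $\cR_k$ there are more than $\text{const}\cdot j^{n+1}$ monomials of degree $j$, so for large $j$ these are linearly dependent. This proves (b).

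To check (a), fix $x\in M$. Choose coordinates $z_1,\dots,z_n$ centered at $x$, and a holomorphic frame $e$ of $L$, such that
$$
e^{-C|z|^2}\le|e|^2\le e^{-|z|^2/C}
$$
on a small ball. Let $\chi$ be a cut off supported in this ball and equal to $1$ near $x$, and put $z_0=1$. Apply Lemma 4.4 to $\sigma_i=\chi z_ie^m$, $0\le i\le n$, with $\rho=a_0r$. Since $\|e^\rho\db\sigma_i\|$ is exponentially small in $m$, we obtain holomorphic sections $s_i$ with $\|e^\rho(s_i-\sigma_i)\|$ exponentially small.

By Cauchy's estimates on the ball $|z|<m^{-1/2}$, the $1$--jet of $s_i/e^m$ at $x$ tends to that of $z_i$ as $m\to\infty$. So we can fix $m$ in such a way that $x\in X_s$, where $s=(s_0,\dots,s_n)$. By Lemma 4.3 the $s_i$ tend to $0$ at infinity. Therefore $-\log|s_0|^2$ is a strictly plurisubharmonic exhaustion function of $\{s_0\ne0\}$. By Grauert's theorem this set is Stein, and then so is $X_s$.

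It remains to show that $A^1(X_s,F_s)$ is finite dimensional. Multiplying (4.1) by $\chi_R^2$ and integrating by parts, we find $\nabla s_i\in L^2$. By (3.1), then, $J=J_s$ is in $L^{2/n}$. Let $g\in A^1(X_s,F_s)$. As $\Sigma$ is bounded, (3.2) shows that $gJ^2\in L^1$. In particular $gJ^2$ has at worst simple poles along $M\setminus X_s$. So $gJ^2\cdot J\cdot s_0$ is holomorphic on $M$, and belongs to $\cN(E)$ with
$$
E=K_M^3\otimes L^{m(3n+4)} .
$$
The curvature of $E$ is $-3\Ric+m(3n+4)\theta$, which is bounded above by a multiple of $\omega$. By Lemma 4.1, $\cN(E)$ is finite dimensional, and hence so is $A^1(X_s,F_s)$. By Theorem 1.1, $(X_s,F_s)$ is algebraic.
\end{proof}

For the volume formula (1.1) we need a statement of Phragm\'en--Lindel\"of type.

\begin{lem}
Let $a\ge a_0$ and $m\ge m(a)$. If a holomorphic section $s$ of $L^m$ satisfies $|s|=O(e^{ar})$, then it tends to $0$ at infinity.
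\end{lem}

\begin{proof}
The space $H$ of holomorphic sections $t$ of $L^m$ with $e^{ar}t\in L^2$ is finite dimensional by Lemma 4.1. Apply Lemma 4.4 with
$$
\sigma=\chi_Rs,\qquad\rho=a(|r-R|-R).
$$
Note that $\rho=-ar$ where $r\le R$, and $\rho=ar-2aR$ where $r\ge R$. The latter shows that the resulting holomorphic section $s_R$ is in $H$. The former shows that $e^\rho|\db\sigma|$ is bounded independently of $R$. This function is supported where $r\ge R-1$, on a set whose volume tends to $0$. Hence $s_R\to s$ in $L^2_{\rm loc}$ as $R\to\infty$. So $s\in H$, and Lemma 4.3 applies.
\end{proof}

We now recall what is needed from birational geometry. Write a smooth quasiprojective variety as $U=Y\setminus B$, with $Y,B$ as in (2.2). The algebra
$$
S(U)=\bigoplus S_m(U),\qquad S_m(U)=H^0(Y,m(K_Y+B)),
$$
of pluricanonical forms depends only on $U$, and so does $v(U)=\vol(K_Y+B)$. If $U$ is Zariski open in $U'$, we can choose compactifications related by a morphism $\nu:Y\to Y'$. Then $K_Y+B=\nu^*(K_{Y'}+B')+G$ with $G$ effective, and so $S(U')\subset S(U)$, see \cite[Chapter 11]{I}. We will use two deeper results.

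(HMX) In each dimension, the numbers $v(U)$ satisfy the descending chain condition, \cite[Theorem 1.3]{HMX}.

(FKL) If $D$ is big, $G$ is effective, and $\vol(D-G)=\vol D$, then $h^0(m(D-G))=h^0(mD)$ for all $m$, \cite[Theorem A]{FKL}.

\begin{proof}[Proof of Theorem 1.3]
Theorem 1.2 applies with $L=K_M$ and $\theta=-\Ric$, and gives an exhaustion by varieties $U_j$. The sections $s_i$ constructed in its proof are bounded, so they are in $R(M)$. By (2.2), $R(M)\subset S(U_j)$ for all $j$. In particular $v(U_j)>0$. Moreover $K_{U_j}$ is ample, since one of its powers is the pull back of $\cO(1)$ by an unramified morphism.

The sequence $v(U_j)$ is nonincreasing. By (HMX) we can assume it is constant, after dropping finitely many terms. By (FKL) all $S(U_j)$ are then equal to one algebra $S$, whose elements are therefore holomorphic on $M$. Let $U_1=Y\setminus B$ and $Z=M\setminus U_1$.

{\it The codimension of $Z$.} Suppose $Z$ has a component of codimension one. Then some $U_j\setminus U_1$ contains an irreducible hypersurface $P$. By ampleness there is a regular pluricanonical form $t$ on $U_j\setminus P$ with a pole along $P$. Choose $s\in R_m(M)$ that does not vanish identically on $P$, and a compactification $(Y',B')$ of $U_j\setminus P$. By (2.2), as a section of $m(K_{Y'}+B')$, $s$ vanishes on all of $B'$. So for large $l$
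$$
s^lt\in S(U_j\setminus P)\subset S(U_1)=S .
$$
But $s^lt$ has a pole along $P$, a contradiction.

{\it The volume.} By \cite[Theorem 1.1]{NT}, on a complete K\"ahler manifold with $\theta\ge C^{-1}\omega$ the spaces $H_m$ of holomorphic $L^2$ sections of $K_M\otimes L^{m-1}$ satisfy
$$
\liminf_{m\to\infty}n!\,m^{-n}\dim H_m\ge\int_M(\theta/2\pi)^n .
$$
Since $H_m\subset R_m(M)\subset S_m$, the left side of (1.1) is at most the right side.

For the opposite inequality fix a nonzero $s\in R_m(M)$ that tends to $0$ at infinity. Take $k$ so large that $S_k\ne0$, and let $t_0,\dots,t_N$ be a basis of $sS_k$. Put $l=k+m$. By (2.2), $t_i\in R_l(M)$. So by Lemma 4.3 with $p=2/l$, we have $|t_i|=O(e^{ar})$ for some $a\ge a_0$.

Fix $q$ with $qm\ge m(a)$. We claim that $t_i^js^q$ tends to $0$ at infinity for every $j\ge0$. This is clear for $j=0$. If it holds for $j$, then $|t_i^{j+1}s^q|=O(e^{ar})$, and Lemma 4.5 gives it for $j+1$. Consequently
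$$
u=\frac1{jl+qm}\log\Big(\big(\textstyle\sum_i|t_i|^2\big)^j|s|^{2q}\Big)
$$
tends to $-\infty$ at infinity. Let $\Phi=(t_0:\dots:t_N)$, and let $\omega_{FS}$ be the Fubini--Study form in the class $c_1(\cO(1))$. Where $u$ is finite,
$$
\theta+i\partial\db u=\frac{2\pi j}{jl+qm}\,\Phi^*\omega_{FS}.
$$
Let $\psi$ be a smooth convex function on $\bR$, constant near $-\infty$ and equal to the identity on $[-T,\infty)$. Then $\psi(u)$ is smooth on $M$ and constant outside a compact set, and $\theta+i\partial\db\psi(u)\ge0$. By Stokes's theorem
$$
\int_{\{u>-T\}}(\theta+i\partial\db u)^n\le\int_M(\theta+i\partial\db\psi(u))^n=\int_M\theta^n .
$$
Letting first $T$ and then $j$ tend to infinity, we obtain
$$
\int_M\Phi^*\omega_{FS}^n\le(k+m)^n\int_M(\theta/2\pi)^n .
$$
The left side is the moving self intersection number of $|k(K_Y+B)|$. Divided by $k^n$, it has upper limit $\vol(K_Y+B)$, by Fujita's theorem, \cite[Theorem 11.4.11]{La}. This proves (1.1), and with it (i).

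{\it Quasiprojectivity.} The case of finite Betti numbers is covered by Theorem 1.2. Suppose $S$ is finitely generated. Then $V=\operatorname{Proj}S$ is a normal projective variety, birational to $Y$. Since $R(M)\subset S$, the natural birational maps $U_j\dashrightarrow V$ are unramified morphisms. By Zariski's main theorem they are open immersions. Their images form an increasing sequence of Zariski open subsets of $V$, which must be stationary. Hence $M=U_j$ for large $j$. Finally, $S$ is finitely generated when $n\le4$, see \cite{F}.
\end{proof}

\begin{proof}[Proof of Corollary 1.4]
By (1.1), a finite volume of the kind considered equals $(2\pi)^nv(U)/n!$ for some smooth quasiprojective $n$--fold $U$. So the corollary follows from (HMX).
\end{proof}

\end{document}
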